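\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\dist}{\operatorname{dist}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}

\title{\bf Boundary Spin Correlations\\ in the Critical Ising Model}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
For the critical Ising model on the square lattice with free boundary conditions, we find the scaling limit of the boundary spin correlations in Jordan domains with rectifiable boundary, along lattice approximations of asymptotically minimal perimeter. After averaging along the boundary, the correlations converge to the conformally covariant Pfaffian, multiplied at each point by an explicit nonconstant function of the normal direction. At $C^{1,s}$ boundary points, and at corners of any opening in $(0,2\pi)$, we also obtain the asymptotics of individual correlations. No part of the boundary is required to be straight. The proofs rest on two boundary estimates for the fermionic observable which hold down to the lattice scale.

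\bigskip
\noindent{\it MSC2020:} 82B20, 82B27, 30G25.

\noindent{\it Keywords:} Ising model; boundary correlations; lattice effects; discrete holomorphic functions; Rellich estimates.
\end{abstract}

\tableofcontents

\section{Introduction}

In this paper we determine the scaling limit of the correlations of boundary spins in the critical planar Ising model, in domains whose boundary may be curved or rough. Conformal field theory predicts that a spin on a free boundary behaves as a primary field of dimension $1/2$ \cite{Cardy}. In the interior of a domain the corresponding predictions are theorems \cite{HS,CHI1,CHI2}. On the boundary, convergence of the correlations themselves, as opposed to their ratios, has required the boundary to be straight near the marked points. We remove this assumption. It turns out that the lattice leaves a trace in the limit, and that this trace can be computed exactly.

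We identify $\mathbb{R}^2$ with $\C$ and put $\alpha=\sqrt2-1=\tan(\pi/8)$. The points of $\delta\Z^2$ are called vertices. The points of the dual lattice $\delta\Z^2+\delta(1+i)/2$ are called faces. An edge of $\delta\Z^2$ is identified with its midpoint. A \emph{lattice domain} $D$ of mesh $\delta$ is the interior of a simple closed path in the dual lattice, or one of the two sides of a doubly infinite simple path in that lattice. Let $V(D)=D\cap\delta\Z^2$. Let $E(D)$ be the set of edges with at least one endpoint in $V(D)$, and $\partial E(D)$ the set of those with exactly one. A boundary edge $e\in\partial E(D)$ is the midpoint of a side of $\partial D$ of length $\delta$. We write $v_e$ for its endpoint in $D$ and $n_e\in\{\pm1,\pm i\}$ for the outward normal.

For bounded $D$, let $\langle\,\cdot\,\rangle$ denote expectation under the probability measure on $\{\pm1\}^{V(D)}$ proportional to $\exp\big(J\sum\sigma_v\sigma_{v'}\big)$. The sum runs over adjacent pairs in $V(D)$, and $\tanh J=\alpha$. The boundary spins are $\sigma_e=\sigma_{v_e}$, $e\in\partial E(D)$.

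Let $\Omega$ be a bounded Jordan domain and $\Phi$ a conformal map of $\Omega$ onto the unit disk, extended continuously to $\overline\Omega$. For bounded lattice domains $\Omega_\delta$, with $\delta\to0$ along a sequence, we write $\Omega_\delta\to\Omega$ if suitable counterclockwise parametrizations of $\partial\Omega_\delta$ converge uniformly to one of $\partial\Omega$. For distinct points of the unit circle define the Pfaffian
\begin{equation}\label{pf}
\mathcal K(\zeta_1,\dots,\zeta_{2k})=\sum_{\varpi}(-1)^{{\rm cr}(\varpi)}\prod_{\{i,j\}\in\varpi}\frac1{|\zeta_i-\zeta_j|},
\end{equation}
where $\varpi$ runs over all pairings and ${\rm cr}(\varpi)$ is the number of crossing pairs of chords $[\zeta_i,\zeta_j]$. Finally, define $\ell$ on the unit circle by
\begin{equation}\label{ell}
\ell(e^{i\theta})=\frac{\cos(\theta/2-\pi/8)}{\cos(\pi/8)}\quad\text{for } 0\le\theta\le\frac\pi2,
\qquad \ell(in)=\ell(n).
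\end{equation}

\begin{theorem}\label{main1}
Let $\Omega$ be a bounded Jordan domain with rectifiable boundary and outward unit normal $n$. Suppose that $\Omega_\delta\to\Omega$ and
\begin{equation}\label{per}
{\rm length}(\partial\Omega_\delta)\to\int_{\partial\Omega}\big(|\Re n|+|\Im n|\big)\,ds.
\end{equation}
Let $\varphi$ be a continuous function on $\C^{2k}$ that vanishes in a neighborhood of the diagonals $\{x_i=x_j\}$, $i\ne j$. Then
\begin{equation}\label{lim1}
\begin{aligned}
&\lim_{\delta\to0}\ \delta^k\sum_{e_1,\dots,e_{2k}\in\partial E(\Omega_\delta)}
\varphi(e_1,\dots,e_{2k})\,\langle\sigma_{e_1}\cdots\sigma_{e_{2k}}\rangle\\
&\quad=\frac1{(\pi\alpha)^k}\int_{(\partial\Omega)^{2k}}\varphi\cdot
\mathcal K\big(\Phi(x_1),\dots,\Phi(x_{2k})\big)\prod_{j=1}^{2k}\ell\big(n(x_j)\big)\,|\Phi'(x_j)|^{1/2}\,ds(x_j).
\end{aligned}
\end{equation}
\end{theorem}

Correlations of odd order vanish by symmetry. The right side of (\ref{per}) is the length of $\partial\Omega$ in the norm $|z|_1=|\Re z|+|\Im z|$. By lower semicontinuity, no approximation can have a smaller limiting perimeter. Some condition of this kind is necessary (see Remark \ref{comb}). The hypotheses hold for polygons whose sides are approximated by monotone staircases. They also hold if $\Omega$ is a $C^1$ domain with finitely many points of horizontal or vertical tangency and $V(\Omega_\delta)=\Omega\cap\delta\Z^2$. In the unit disk, for example, the limiting two-point density is
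$$
\frac{1+\sqrt2}{\pi}\cdot\frac{\ell(x)\,\ell(y)}{|x-y|}.
$$
Since $\ell$ varies between $1$ and $1/\cos(\pi/8)=1.082\ldots$, this limit is not rotation invariant.

The two-point function on the boundary of an axis-parallel half-plane was computed by McCoy and Wu \cite{MW}. Their result has been extended to non-integrable perturbations, in the same geometry, in \cite{CGG}. Hongler \cite[Theorem 5]{Hongler} proved convergence in bounded domains at points lying on horizontal or vertical parts of the boundary. Galashin \cite{Galashin} pointed out that this does not cover even the unit disk. He obtained a limit in the disk for a different family of graphs, the rhombus tilings of regular polygons, from an exact formula. For rough boundaries there are bounds in terms of discrete harmonic measure \cite{DHN}, and convergence theorems for ratios in which the local factors cancel \cite{HK,CHI2}.

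Kennedy and Lawler \cite{KL} conjectured that a factor depending on the slope of the boundary survives in the scaling limit of the self-avoiding walk. By Kramers--Wannier duality, $\langle\sigma_a\sigma_b\rangle$ is the normalized partition function of an Ising interface from $a$ to $b$. Thus Theorem \ref{main1} proves the Ising analogue of their conjecture, with the correction function in closed form.

Our second result concerns individual spins. We call $x\in\partial\Omega$ a \emph{regular point of order} $p$, where $p>1/2$, if near $x$ the boundary consists of two $C^{1,s}$ arcs, $s>0$, meeting at the interior angle $\pi/p$. Smooth points correspond to $p=1$. At a regular point the limit
\begin{equation}\label{cphi}
C_\Phi(x)=\lim_{z\to x}\frac{|\Phi(z)-\Phi(x)|}{|z-x|^p}
\end{equation}
exists and is positive \cite[Theorem 3.9]{Pom}. We say that edges $e_\delta\in\partial E(\Omega_\delta)$ \emph{converge to $x$ with profile} $U$ if $e_\delta\to x$ and, for some constant $K$:
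\begin{itemize}
\item[(a)] in a fixed neighborhood of $x$, the sets $\Omega_\delta$ and $\Omega$ differ only within distance $K\delta$ of $\partial\Omega$;
\item[(b)] $|e_\delta-x|\le K\delta$ in the case $p\ne1$;
\item[(c)] on each bounded set, $\delta^{-1}(\Omega_\delta-v_{e_\delta})$ coincides for small $\delta$ with an unbounded lattice domain $U$ of mesh $1$.
\end{itemize}

\begin{theorem}\label{main2}
Let $\Omega$ be a bounded Jordan domain and $\Omega_\delta\to\Omega$. Let $x_1,\dots,x_{2k}$ be distinct regular points of orders $p_1,\dots,p_{2k}$. Suppose that $e_j=e_{j,\delta}$ converges to $x_j$ with profile $U_j$. Then
\begin{equation}\label{lim2}
\lim_{\delta\to0}\frac{\langle\sigma_{e_1}\cdots\sigma_{e_{2k}}\rangle}{\delta^{(p_1+\dots+p_{2k})/2}}
=\frac{\mathcal K\big(\Phi(x_1),\dots,\Phi(x_{2k})\big)}{(\pi\alpha)^k}\prod_{j=1}^{2k}m(U_j)\,C_\Phi(x_j)^{1/2},
\end{equation}
where $m(U)\in(0,\infty)$ depends only on $U$.
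\end{theorem}

Suppose that $\Omega$ is $C^{1,s}$ and $V(\Omega_\delta)=\Omega\cap\delta\Z^2$. Then $\Omega_\delta$ is locally a union of parallel columns whose heights change by a bounded number of steps from one column to the next. So every sequence of boundary edges has a subsequence converging with some profile, and Theorem \ref{main2} describes all subsequential limits at distinct points. The amplitude $m(U)$ is defined in (\ref{m}) through a boundary value problem in $U$. It equals $1$ for an axis-parallel half-plane and $2\sin(\pi/8)$ for a diagonal one. At a corner of opening $\vartheta$, (\ref{lim2}) gives the scaling dimension $\pi/(2\vartheta)$ predicted in \cite{Cardy,BPP}, with exact asymptotics. For the discretization of a straight line of any slope, the boundary value problem was solved by Chelkak and Smirnov \cite[Section 5]{CS}, who used it to normalize their observable on a straight piece of boundary. Sections 5 and 6 extend that part of their work to curved boundaries and corners.

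We now describe the method. We use the fermionic observable $F_a$ of \cite{CS,HS}, whose value at a boundary edge $b$ has modulus $\alpha\langle\sigma_a\sigma_b\rangle$. A bilinear identity for $F_a$ and $F_b$ shows that, in any Jordan domain, the correlations factor asymptotically into the Pfaffian (\ref{pf}) and one weight $\lambda_\delta(e)$ for each edge. Both theorems then reduce to the study of these weights.

For Theorem \ref{main1}, a Rellich type estimate bounds the normalized boundary values of $F_a$ in $L^2$, and the discrete Cauchy theorem identifies the weak limit of $F_a(e)n_e$. (Summing such an identity against known boundary phases is also the basic device of \cite{DS}.) What we need, however, is the weak limit of the modulus. The key point is that $F_a(e)n_e$ is a positive multiple of an eighth root of unity, and that under (\ref{per}) only two neighboring roots occur on most of a typical short arc. On two such rays the modulus agrees with a linear function. Accordingly, $\ell(n)$ arises as the norm of $\sqrt n$ for the norm whose unit ball is a regular octagon. For Theorem \ref{main2} we compare the discrete primitive of $F_a^2$ with a continuous harmonic function. The comparison has a relative error of order $(\delta/d)^{1/2}$ at distance $d$ from the boundary, and it remains valid for $d$ of order $\delta$.

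Section 2 collects the facts on discrete holomorphic functions that we need, and Section 3 gives the factorization. Theorem \ref{main1} is proved in Section 4. The comparison estimate is established in Section 5 and applied in Section 6 to prove Theorem \ref{main2}.

Constants $C,c>0$ may depend on the sequence of domains and on other fixed data, but not on $\delta$. We write $A\approx B$ if $cB\le A\le CB$.

\section{Discrete holomorphic functions}

The material of this section is due to Smirnov \cite{Smirnov} and Chelkak and Smirnov \cite{CS}. We include the short computations in order to fix the constants.

Let $D$ be a lattice domain. The faces of $D$ are the faces in $\overline D$. They are \emph{interior} or \emph{boundary} faces according as they lie in $D$ or on $\partial D$. The letter $\tau$ always runs over $\{\pm1,\pm i\}$. A function $F:E(D)\to\C$ is \emph{s-holomorphic} if, for all $v\in V(D)$ and all $\tau$,
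\begin{equation}\label{shol}
\Re\big(\omega^{1/2}F(v+\delta\tau/2)\big)=\Re\big(\omega^{1/2}F(v+i\delta\tau/2)\big),\qquad\omega=e^{i\pi/4}\tau.
\end{equation}
The common value, defined up to sign, is denoted by $X(v,w)$, where $w=v+\delta\omega/\sqrt2$ is the face between the two edges. We say that $F$ satisfies the \emph{boundary condition} at $e\in\partial E(D)$ if $F(e)n_e^{1/2}$ is real.

Put $\Delta_\delta u(z)=\sum_\tau\big(u(z+\delta\tau)-u(z)\big)$. For $u$ defined on $V(D)$, let
\begin{equation}\label{L}
Lu(v)=\sum_{v'\in V(D),\ v'\sim v}\big(u(v')-u(v)\big)-2\alpha N(v)u(v),
\end{equation}
where $N(v)$ is the number of boundary edges at $v$. The operator $L$ obeys the maximum principle: if $Lu\ge0$ on a finite set $\Lambda$, and $u\le M$ at the vertices of $V(D)\setminus\Lambda$ adjacent to $\Lambda$, where $M\ge0$, then $u\le M$ on $\Lambda$.

\begin{lemma}\label{lemH}
Let $F$ be s-holomorphic in $D$. There is a function $H=H[F]$ on the vertices and faces of $D$, unique up to an additive constant, such that
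\begin{equation}\label{H}
H(v)-H(w)=\sqrt2\,X(v,w)^2
\end{equation}
for each vertex $v$ and each adjacent face $w$. Moreover:
\begin{itemize}
\item[\rm(i)] If $z,z'$ are the two faces adjacent to $e\in E(D)$, or the two endpoints of $e\in E(D)\setminus\partial E(D)$, then
\begin{equation}\label{dH}
H(z')-H(z)=-\Re\big(F(e)^2(z'-z)/\delta\big).
\end{equation}
\item[\rm(ii)] $\sum_\tau\tau F(v+\delta\tau/2)=0$ for $v\in V(D)$, and $\Delta_\delta H\le0$ at interior faces.
\item[\rm(iii)] Suppose that $H=0$ at the boundary faces. If the boundary condition holds at $e$, then $|F(e)|^2=2\alpha H(v_e)$. If it holds at every boundary edge at $v$, then $LH(v)\ge0$.
\item[\rm(iv)] Suppose that $H\ge0$ at all faces. Then $|F(e)|^2\le CH(v)$ for each edge $e$ at $v$, and $H(v)\le CH(w)$ for each interior face $w$ adjacent to $v$.
\end{itemize}
\end{lemma}

\begin{proof}
For either edge $e$ between $v$ and $w$ we have $2X(v,w)^2=|F(e)|^2+\Re(\omega F(e)^2)$. It follows that the increments (\ref{H}) sum to zero around each rhombus formed by the two endpoints and the two faces of an edge, and that (\ref{dH}) holds. Since $D$ is simply connected, $H$ exists.

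The four values $X(v,\cdot)$ determine $F$ on the four edges at $v$. So the solutions of (\ref{shol}) at $v$ form a real space of dimension at most four. One checks that
\begin{equation}\label{PQ}
F(v+\delta\tau/2)=P+\sqrt2\,Q\tau-\overline Q\tau^2,\qquad P,Q\in\C,
\end{equation}
is a solution, and hence is the general one. For these values $\sum_\tau\tau F=0$ and $\sum_\tau\tau F^2=-8\sqrt2|Q|^2$. Around an interior face $w$ the direction $\omega$ is reversed, so $iF(w+\delta\tau/2)$ has the form (\ref{PQ}). By (\ref{dH}) this gives $\Delta_\delta H(w)=-8\sqrt2|Q|^2$, and (ii) follows.

In (iii) we have $H(v_e)=\sqrt2\cos^2(\pi/8)|F(e)|^2=|F(e)|^2/(2\alpha)$ and $n_eF(e)^2=|F(e)|^2$. Therefore $LH(v)=-\Re\sum_\tau\tau F(v+\delta\tau/2)^2\ge0$.

The first bound in (iv) holds because $\sqrt2X(v,\cdot)^2\le H(v)$. For the second, represent $iF$ around $w$ by (\ref{PQ}). Since $H\ge0$ and $\Delta_\delta H(w)=-8\sqrt2|Q|^2$, both $|Q|^2$ and the four increments of $H$ at $w$ are bounded in modulus by $CH(w)$. Using (\ref{dH}) in the directions $1$ and $i$, we get $|P|^2\le CH(w)+C|P||Q|$. Thus $|F|^2\le CH(w)$ around $w$, and (\ref{H}) gives the claim.
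\end{proof}

The following interior estimate is \cite[Theorem 3.12]{CS}, written in our normalization.

\begin{theorem}\label{reg}
Let $F$ be s-holomorphic in $D$ and $e\in E(D)$. Suppose that $B(e,r)\subset D$, that $r\ge C\delta$, and that $|H[F]|\le M$ in $B(e,r)$. Then, for each edge $e'$ with $|e-e'|=\delta/\sqrt2$,
$$
|F(e)|+\frac r\delta\,|F(e)-F(e')|\le C\Big(\frac{\delta M}r\Big)^{1/2}.
$$
The constant $C$ is absolute.
\end{theorem}

\begin{remark}\label{compact}
Let $F_\delta$ be s-holomorphic of mesh $\delta\to0$, with $H[F_\delta]$ locally uniformly bounded in an open set. By Theorem \ref{reg}, along a subsequence $\delta^{-1/2}F_\delta\to f$ and $H[F_\delta]\to h$ locally uniformly. By Lemma \ref{lemH}, $f$ is holomorphic and $dh=-\Re(f^2dz)$.
\end{remark}

Now let $D$ be bounded and $a\in\partial E(D)$. Choose $\theta(a)$ with $n_a=e^{i\theta(a)}$. Extend $\theta$ to the other boundary edges by going once counterclockwise along $\partial D$ and adding the turning angles, so that $n_b=e^{i\theta(b)}$.

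\begin{lemma}\label{obs}
There is an s-holomorphic function $F_a$ in $D$ such that
\begin{equation}\label{bv}
F_a(a)=-ie^{-i\theta(a)/2},\qquad F_a(b)=\alpha\langle\sigma_a\sigma_b\rangle\,e^{-i\theta(b)/2}\quad\text{for } b\in\partial E(D)\setminus\{a\}.
\end{equation}
\end{lemma}

\begin{proof}
This is the spin observable
$$
F_a(e)=e^{-i(\theta(a)+\pi)/2}\,Z^{-1}\sum_\Gamma\alpha^{|\Gamma|}e^{-i\,{\rm wind}(\Gamma)/2}.
$$
Here $\Gamma$ runs over the sets of edges and half-edges in $D$ that decompose into loops and a path from the midpoint $a$ to the midpoint $e$, the path being empty if $e=a$. Its length in lattice units is $|\Gamma|$, and ${\rm wind}(\Gamma)$ is the total turning of the path in a decomposition without crossings. The constant $Z$ is the sum of $\alpha^{|\Gamma|}$ over configurations of loops only. The function $F_a$ is s-holomorphic by \cite[Section 2.2]{CS}; see also \cite{HS}. Every such path from $a$ to a boundary edge $b$ turns by $\theta(b)-\theta(a)-\pi$. So (\ref{bv}) is the high-temperature expansion of $\langle\sigma_a\sigma_b\rangle$, the factor $\alpha$ coming from the two half-edges.
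\end{proof}

Since $n_eF_a(e)^2$ is real at every boundary edge, including $a$, (\ref{dH}) shows that $H_a=H[F_a]$ is constant on the boundary faces. We take this constant to be zero. Then $H_a\ge0$ at faces by superharmonicity, and at vertices by (\ref{H}). Also $LH_a\ge0$ except at $v_a$.

\section{Factorization in Jordan domains}

In this section $\Omega$ is any bounded Jordan domain and $\Omega_\delta\to\Omega$. For small $\delta$, a given compact subset of $\Omega$ lies in $\Omega_\delta$, and a given compact subset of $\C\setminus\overline\Omega$ lies outside $\Omega_\delta$. Let $w_\delta$ be a face nearest to $\Phi^{-1}(0)$, and set
\begin{equation}\label{lambda}
\lambda_\delta(a)=H_a(w_\delta)^{1/2},\qquad d_\delta(z)=\delta+\dist(z,\partial\Omega_\delta).
\end{equation}
The first two lemmas are versions of results in \cite[Section 5]{CS}, with the normalization taken at an interior point.

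\begin{lemma}\label{apriori}
Let $a=a_\delta\in\partial E(\Omega_\delta)$ converge to $x\in\partial\Omega$, and let $r>0$. For small $\delta$ we have $\lambda_\delta(a)>0$, and outside $B(x,r)$,
\begin{equation}\label{ap}
H_a\le C\lambda_\delta(a)^2d_\delta^{\,\nu},\qquad|F_a|^2\le C\delta\lambda_\delta(a)^2d_\delta^{\,\nu-1},
\end{equation}
where $\nu\in(0,1)$ is an absolute constant.
\end{lemma}

\begin{proof}
We may assume that $r$ is small. Write $\lambda=\lambda_\delta(a)$. Consider simple random walk on the faces, started at $w$ and stopped on $\partial\Omega_\delta$. Along it $H_a$ is a nonnegative supermartingale. By the maximal inequality, any set of trajectories of probability at least $c$ contains one on which $H_a\le(2/c)H_a(w)$.

By the invariance principle, with probability at least $c$ the walk from $w_\delta$ makes a circuit around a given compact subset of $\Omega$ before it is stopped. Lemma \ref{lemH}(iv) and the maximum principle then give $H_a\le C\lambda^2$ on that compact set.

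Next choose $x_\pm\in\partial\Omega$ on the two sides of $x$, such that the arc from $x_-$ to $x_+$ through $x$ lies in $B(x,r/4)$. Choose $z_1\in\Omega$ that can be joined to both $x_\pm$ by curves in $\Omega\cap B(x,r/4)$. Fix a small $\epsilon>0$. For either sign, with probability at least $c$ the walk from the face nearest $z_1$ stays in $B(x,r/3)$ and is stopped within $\epsilon$ of $x_\pm$. Indeed, it can follow the curve until it is within $\epsilon/4$ of $x_\pm$, and then attempt a circuit in the annulus $\epsilon/2<|z-x_\pm|<\epsilon$, which is crossed by $\partial\Omega_\delta$.

From two such trajectories we extract a simple dual path in $B(x,r/3)$ on which $H_a\le C\lambda^2$. It is a crosscut of $\Omega_\delta$ with endpoints near $x_\pm$. If $\epsilon$ and $\delta$ are small, the convergence of the boundary curves shows that the side of the crosscut containing $v_a$ lies in $B(x,r/3)$. An edge crossing the crosscut has both endpoints adjacent to an interior face of it, so $H_a\le C\lambda^2$ at these endpoints. The maximum principle on the other side gives $H_a\le C\lambda^2$ outside $B(x,r/2)$. The same bound holds for $|F_a|^2$ outside $B(x,r)$. As $\langle\sigma_a\sigma_b\rangle>0$ for all $b$, it follows that $\lambda>0$.

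The operator $L/4$ generates the following walk on $V(\Omega_\delta)$. It picks one of the four edges at random and crosses it, unless it is a boundary edge. In that case the walk is killed with probability $2\alpha<1$ and otherwise stays put. Suppose that it starts at $v$, with $d_\delta(v)\le\rho\le cr$. With probability at least $c$ it is killed before leaving $B(v,5\rho)$, since any circuit around $B(v,2\rho)$ in that disk crosses $\partial\Omega_\delta$. By iteration, the probability of traveling distance $r/8$ alive is at most $Cd_\delta(v)^\nu$. Since $LH_a\ge0$, this gives the first bound in (\ref{ap}) outside $B(x,3r/4)$, at vertices and hence at faces. The second bound follows from Theorem \ref{reg} where $d_\delta\ge C\delta$, and from Lemma \ref{lemH}(iv) elsewhere.
\end{proof}

\begin{lemma}\label{conv}
Let $a\to x$ as above and $\zeta=\Phi(x)$. Define
\begin{equation}\label{hf}
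h_x=\frac{1-|\Phi|^2}{|\zeta-\Phi|^2},\qquad f_x=\frac{i(2\zeta\Phi')^{1/2}}{\zeta-\Phi}\qquad\text{in }\Omega,
\end{equation}
and $h_x=0$ outside $\Omega$. Then $\lambda_\delta(a)^{-2}H_a-h_x\to0$ uniformly outside each neighborhood of $x$. For a suitable choice of signs, $\pm\delta^{-1/2}\lambda_\delta(a)^{-1}F_a\to f_x$ locally uniformly in $\Omega$.
\end{lemma}

\begin{proof}
Apply Remark \ref{compact} to $F_a/\lambda_\delta(a)$. A subsequential limit $h$ is nonnegative and harmonic, and $h(\Phi^{-1}(0))=1$. By (\ref{ap}) it vanishes continuously on $\partial\Omega\setminus\{x\}$. The Herglotz representation gives $h=h_x=\Re\frac{\zeta+\Phi}{\zeta-\Phi}$, and so $f^2=f_x^2$. Uniformity up to the boundary follows from (\ref{ap}).
\end{proof}

We can now separate the local factors from the global one. The resulting convergence of ratios is of the kind proved in \cite{HK}. Here we need the exact normalization.

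\begin{theorem}\label{factor}
Suppose that $e_j\in\partial E(\Omega_\delta)$ converge to distinct points $x_j\in\partial\Omega$, $1\le j\le2k$. Then
\begin{equation}\label{fac}
\frac{\langle\sigma_{e_1}\cdots\sigma_{e_{2k}}\rangle}{\lambda_\delta(e_1)\cdots\lambda_\delta(e_{2k})}\to\Big(\frac{2\pi}\alpha\Big)^k\mathcal K\big(\Phi(x_1),\dots,\Phi(x_{2k})\big).
\end{equation}
\end{theorem}

\begin{proof}
For spins in cyclic order on the outer face of a planar graph, the correlation is the Pfaffian of the two-point correlations \cite{GBK}. So it suffices to treat two edges $a\to x$ and $b\to x'$. Let $\zeta=\Phi(x)$ and $\zeta'=\Phi(x')$. On the faces define
$$
B_\delta=\frac{H[F_a+F_b]-H[F_a-F_b]}{4\lambda_\delta(a)\lambda_\delta(b)},\qquad B_\delta(w_\delta)=0.
$$
By (\ref{dH}), its increment from $w$ to $w'$ across an edge $e$ is
\begin{equation}\label{dB}
-\frac{\Re\big(F_a(e)F_b(e)(w'-w)/\delta\big)}{\lambda_\delta(a)\lambda_\delta(b)}.
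\end{equation}
Along the boundary $w'-w=\pm i\delta n_e$. By (\ref{bv}), $B_\delta$ is therefore constant on each of the two arcs of $\partial\Omega_\delta\setminus\{a,b\}$, and the two constants differ by $\alpha\langle\sigma_a\sigma_b\rangle/(\lambda_\delta(a)\lambda_\delta(b))$.

By Lemma \ref{conv}, $\pm B_\delta$ converges locally uniformly to
$$
B=\Re\int f_xf_{x'}\,dz=\pm\frac2{|\zeta-\zeta'|}\arg\frac{\zeta'-\Phi}{\zeta-\Phi}+{\rm const},
$$
where we used that $(\zeta\zeta')^{1/2}/(\zeta'-\zeta)$ is purely imaginary. The function $B$ has constant boundary values on the two arcs of $\partial\Omega\setminus\{x,x'\}$, and these differ by $2\pi/|\zeta-\zeta'|$.

It remains to show that the boundary values converge. Let $z\in\Omega$ be close to a fixed point of one of the two arcs. Join the face nearest $z$ to $\partial\Omega_\delta$ by a dual path following a shortest segment. It ends on the corresponding arc of $\partial\Omega_\delta$. By (\ref{ap}), the increments (\ref{dB}) along it are at most $C\delta d_\delta^{\,\nu-1}$, so their sum is at most $Cd_\delta(z)^\nu$. Letting $\delta\to0$, and then letting $z$ tend to the chosen boundary point, we obtain (\ref{fac}).
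\end{proof}

\section{Rellich estimates and proof of Theorem \ref{main1}}

Here we work under the hypotheses of Theorem \ref{main1}. Fix $x\in\partial\Omega$ and boundary edges $a\to x$. Let $f=f_x$ and $f_\delta=\pm\delta^{-1/2}\lambda_\delta(a)^{-1}F_a$, with the signs of Lemma \ref{conv}.

Let $\psi=\Phi^{-1}$. Since $\partial\Omega$ is rectifiable, $\psi'$ belongs to the Hardy space $H^1$. Moreover, $\psi$ is absolutely continuous on the circle, and sets of length zero correspond under $\psi$ \cite[Theorem 6.8]{Pom}. In particular $\Phi'$ and $f$ have boundary values almost everywhere, with $\Phi'n=|\Phi'|\Phi$. By (\ref{hf}),
\begin{equation}\label{fbd}
f^2n=|f|^2=\frac{2|\Phi'|}{|\Phi(x)-\Phi|^2}\qquad\text{a.e. on }\partial\Omega.
\end{equation}

\begin{lemma}\label{rellich}
For each $r>0$ and small $\delta$,
$$
\delta\sum_{e\in\partial E(\Omega_\delta),\ |e-x|\ge r}|f_\delta(e)|^2\le C.
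$$
\end{lemma}

\begin{proof}
Let $h_\delta=\lambda_\delta(a)^{-2}H_a$, so that $\delta|f_\delta(e)|^2=2\alpha h_\delta(v_e)$ for boundary edges $e\ne a$. Take a smooth $\eta\ge0$ that vanishes near $x$ and equals $1$ outside $B(x,r/2)$. Summing $\eta Lh_\delta\ge0$ by parts, we get
$$
\delta\sum_{e\in\partial E(\Omega_\delta)}\eta(v_e)|f_\delta(e)|^2\le\sum_{v\in V(\Omega_\delta)}h_\delta(v)\sum_{v'\in V(\Omega_\delta),\ v'\sim v}\big(\eta(v')-\eta(v)\big).
$$
The inner sum vanishes near $x$. It is $O(\delta^2)$ if $N(v)=0$, and $O(\delta)$ at the other $O(\delta^{-1})$ vertices. Since $h_\delta$ is bounded away from $x$ by Lemma \ref{apriori}, the right side is bounded.
\end{proof}

\begin{lemma}\label{cauchy}
For $\eta\in C_c^\infty(\C\setminus\{x\})$,
$$
\delta\sum_{e\in\partial E(\Omega_\delta)}\eta(v_e)f_\delta(e)n_e\to\int_{\partial\Omega}\eta fn\,ds.
$$
\end{lemma}

\begin{proof}
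Multiply the identity in Lemma \ref{lemH}(ii) by $\delta\eta(v)$ and sum over $v$. This shows that the left side equals
$$
\delta\sum\tau f_\delta(v+\delta\tau/2)\big(\eta(v+\delta\tau)-\eta(v)\big),
$$
summed over $\tau\in\{1,i\}$ and all $v$ with $v,v+\delta\tau\in V(\Omega_\delta)$. Near the support of $\eta$ we have $|f_\delta|\le Cd_\delta^{-1/2}$. As the perimeters are bounded, at most $Ct\delta^{-2}$ edges satisfy $d_\delta\le t$, so these edges contribute $O(t^{1/2})$. By Lemma \ref{conv} the sum tends to $\int_\Omega f\,(\partial_1\eta+i\partial_2\eta)$.

Apply the divergence theorem in $\{|\Phi|<\rho\}$ and let $\rho\to1$. The boundary integrals converge, because $(f\circ\psi)\psi'$ is a constant multiple of $(\psi')^{1/2}/(\Phi(x)-\,\cdot\,)$ and $(\psi')^{1/2}\in H^2$. This gives the stated limit.
\end{proof}

Let $T$ be the right side of (\ref{per}). Parametrize $\partial\Omega$ counterclockwise by $\gamma:[0,T]\to\C$, with $\gamma(0)=x$ and $|\gamma'|_1=1$ a.e. Let $\gamma_\delta$ be the counterclockwise arclength parametrization of $\partial\Omega_\delta$ starting at $a$. Length in the norm $|\cdot|_1$ is lower semicontinuous on each subarc, and by (\ref{per}) the total lengths converge. Hence the lengths of all subarcs converge, and $\gamma_\delta\to\gamma$ locally uniformly on $[0,T)$.

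When $\gamma_\delta(t)$ lies in the open side with midpoint $e\ne a$, put $\theta_\delta(t)=\theta(e)$ and $g_\delta(t)=f_\delta(e)n_e$. By (\ref{bv}),
\begin{equation}\label{phase}
g_\delta(t)=\pm|g_\delta(t)|\,e^{i\theta_\delta(t)/2},
\end{equation}
with a sign independent of $t$. The next lemma controls the real number $\theta_\delta$, and not only its class modulo $2\pi$.

\begin{lemma}\label{coherent}
Suppose that $\gamma$ is differentiable at $t_0\in(0,T)$, with $|\gamma'(t_0)|_1=1$. Let $I=[t_0-r,t_0+r]$. There are sets $I_\delta\subset I$ such that $|\theta_\delta(t)-\theta_\delta(t')|\le\pi/2$ for $t,t'\in I_\delta$, and
$$
\limsup_{\delta\to0}|I\setminus I_\delta|=o(r)\qquad\text{as } r\to0.
$$
\end{lemma}

\begin{proof}
After a rotation by a multiple of $\pi/2$, we may assume that $\gamma'(t_0)$ lies in the closed first quadrant. Let $u(z)=\Re z+\Im z$. Then $u(\gamma'(t_0))=1$ and $u(\gamma_\delta')=\pm1$. The set $R_\delta=\{t\in I:u(\gamma_\delta'(t))=-1\}$ satisfies
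$$
2|R_\delta|=2r-u\big(\gamma_\delta(t_0+r)-\gamma_\delta(t_0-r)\big),
$$
and the limit of the right side as $\delta\to0$ is $o(r)$. Let $I_\delta$ be the set of $t\in I$ where $\theta_\delta$ is defined and the uncentered maximal function of the indicator of $R_\delta$ is less than $1/2$. The weak type inequality gives $|I\setminus I_\delta|\le C|R_\delta|$. Furthermore,
\begin{equation}\label{secant}
u\Big(\frac{\gamma_\delta(t')-\gamma_\delta(t)}{t'-t}\Big)>0\qquad\text{for } t\in I_\delta,\ t'\in I\setminus\{t\}.
\end{equation}

We now use Hopf's secant map \cite{Hopf}. As $\gamma_\delta$ is injective on $I$, the vector $\gamma_\delta(t_2)-\gamma_\delta(t_1)$ has a continuous argument on the triangle $\{t_1<t_2\}\subset I^2$. This argument extends continuously to the diagonal, except at the corners of the polygon. At a corner its diagonal values jump by the turning angle. So on the diagonal it equals $\theta_\delta$ plus a constant.

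Let $t<t'$ belong to $I_\delta$. Along the broken line from $(t,t)$ through $(t,t')$ to $(t',t')$, the secant stays in the half-plane $\{u>0\}$ by (\ref{secant}). Hence $|\theta_\delta(t)-\theta_\delta(t')|<\pi$. This difference is a multiple of $\pi/2$, so the lemma follows.
\end{proof}

\begin{lemma}\label{modulus}
For $\eta\in C_c(\C\setminus\{x\})$,
$$
\delta\sum_{e\in\partial E(\Omega_\delta)}\eta(e)|f_\delta(e)|\to\int_{\partial\Omega}\eta\,|f|\,\ell(n)\,ds.
$$
\end{lemma}

\begin{proof}
Let $\|\cdot\|$ be the norm on $\mathbb R^2$ whose unit ball is the convex hull of the eighth roots of unity. It is linear on each closed sector between two consecutive roots, and $\|n^{1/2}\|=\ell(n)$ for $|n|=1$. By (\ref{phase}), $\|g_\delta\|=|g_\delta|$.

By Lemma \ref{rellich}, $g_\delta$ is bounded in $L^2_{\rm loc}(0,T)$. By Lemma \ref{cauchy} its only possible weak limit is $g=\big((fn)\circ\gamma\big)|\gamma'|$. Since $fn=\pm|f|n^{1/2}$ by (\ref{fbd}), we have $\|g\|=\big((|f|\ell(n))\circ\gamma\big)|\gamma'|$. It therefore suffices to show that every subsequential weak limit $G$ of $|g_\delta|$ in $L^2_{\rm loc}(0,T)$ equals $\|g\|$.

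Passing to a further subsequence, assume that $|g_\delta|^2dt$ converges weakly to a Radon measure $\varrho$ on $(0,T)$. Almost every $t_0$ is a Lebesgue point of $g$ and $G$, satisfies the hypothesis of Lemma \ref{coherent}, and has $\varrho(I)=O(r)$ for $I=[t_0-r,t_0+r]$. Fix such a point. By (\ref{phase}) and Lemma \ref{coherent}, the values of $g_\delta$ on $I_\delta$ lie in a single sector on which the norm is linear. Thus
$$
\Big\|\int_{I_\delta}g_\delta\,dt\Big\|=\int_{I_\delta}|g_\delta|\,dt.
$$
On the remaining set, the Cauchy--Schwarz inequality gives
$$
\limsup_{\delta\to0}\int_{I\setminus I_\delta}|g_\delta|\,dt\le\varrho(I)^{1/2}\limsup_{\delta\to0}|I\setminus I_\delta|^{1/2}=o(r).
$$
Hence $\int_IG\,dt=\|\int_Ig\,dt\|+o(r)$. Dividing by $2r$ and letting $r\to0$, we find $G(t_0)=\|g(t_0)\|$.
\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{main1}]
Extend $\Phi$ continuously to $\C$. Let $\mu_\delta$ be the measure with mass $\delta^{1/2}\lambda_\delta(e)$ at each $e\in\partial E(\Omega_\delta)$. Theorem \ref{factor} holds along all convergent sequences of edges. By compactness it is therefore uniform over edges whose mutual distances are bounded below. In particular, uniformly for $e$ away from $x$,
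$$
\delta|f_\delta(e)|=\frac{\delta^{1/2}\alpha\langle\sigma_a\sigma_e\rangle}{\lambda_\delta(a)}=\frac{2\pi+o(1)}{|\Phi(x)-\Phi(e)|}\,\mu_\delta(\{e\}).
$$
Lemma \ref{modulus} and (\ref{fbd}) now give
\begin{equation}\label{mu}
\mu_\delta\to\frac{(2|\Phi'|)^{1/2}}{2\pi}\,\ell(n)\,ds
\end{equation}
against continuous functions vanishing near $x$. The measures $\mu_\delta$ do not depend on $x$. Using two choices of $x$ and a partition of unity, we see that (\ref{mu}) holds against all continuous functions. So the product measures converge as well.

The normalized sum in (\ref{lim1}) is the integral against $\mu_\delta^{\otimes2k}$ of $\varphi$ times the left side of (\ref{fac}). Since $(2\pi/\alpha)\cdot2/(2\pi)^2=1/(\pi\alpha)$, the uniform version of (\ref{fac}) yields (\ref{lim1}).
\end{proof}

\begin{remark}\label{comb}
Condition (\ref{per}) cannot be replaced by boundedness of the perimeters. Attach an extra square to every second boundary edge along one side of a lattice rectangle. The law of the old spins is unchanged, and the conditional mean of each new spin is $\alpha$ times its neighbor. Each new square replaces one boundary edge by three. On that side the factor $\ell=1$ in (\ref{lim1}) thus becomes $(1+3\alpha)/2>1$.
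\end{remark}

\section{Estimates down to the lattice scale}

The purpose of the next lemma is to carry information on $H$ from a macroscopic scale to the scale $\delta$. Its last error term describes the boundary layer.

\begin{lemma}\label{barrier}
Let $\Psi$ map a domain $O$ conformally onto the upper half-plane, and let $d(z)=\dist(z,\partial O)$. Let $\rho>0$ and $|\beta|<1$. Suppose that $\{|\Psi|<2\rho\}$ is bounded and that on this set
\begin{equation}\label{hyp}
M^{-1}|\Psi|^\beta\le|\Psi'|\le M|\Psi|^\beta.
\end{equation}
There is $K_0=K_0(\beta,M)$ with the following property.

Let $D$ be a lattice domain of mesh $\delta$, and let $\Lambda$ be the set of its vertices and faces in $\{|\Psi|<\rho\}$. Assume that $d\ge K_0\delta$ on $\Lambda$, and that $d\le K_1\delta$ at the boundary faces in $\Lambda$. Let $F$ be s-holomorphic in $D$ and satisfy the boundary condition at all $e$ with $v_e\in\Lambda$, and let $H=H[F]$ vanish at the boundary faces of $D$. Suppose that $\kappa,\epsilon\ge0$ and that $|H-\kappa\Im\Psi|\le\epsilon\rho^2$ at the vertices and faces of $D$ in $\{\rho\le|\Psi|<2\rho\}$. Then
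\begin{equation}\label{bar}
H-\kappa\Im\Psi\le R\ \text{ at the vertices of }\Lambda,\qquad H-\kappa\Im\Psi\ge-R\ \text{ at the faces of }\Lambda,
\end{equation}
where
$$
R=6\epsilon\rho|\Psi|+C(\kappa+\epsilon\rho)\Big(\frac\delta d\Big)^{1/2}\Im\Psi
$$
and $C$ depends only on $\beta$, $M$ and $K_1$.
\end{lemma}

\begin{proof}
Let
$$
u=\Im\Psi,\qquad\widetilde u=\Re(-i\Psi)^\beta,\qquad q=\Re\Psi^2+4\rho\Im\Psi,\qquad W=(\delta u\widetilde u)^{1/2}.
$$
The functions $u$ and $\widetilde u$ are positive and harmonic in $O$. The function $q$ is harmonic, and $|\Psi|^2\le q\le6\rho|\Psi|$ on $\{|\Psi|<2\rho\}$. By Koebe's theorem, $|\Psi'|\approx u/d$ and $|\Psi^{(j)}|\le Cu/d^j$ for $1\le j\le4$. In particular $B(z,cd(z))\subset\{|\Psi|<2\rho\}$ whenever $|\Psi(z)|<\rho$. By (\ref{hyp}), $\widetilde u\approx u/d$ on $\{|\Psi|<2\rho\}$, and so
\begin{equation}\label{Wsize}
W\approx(\delta/d)^{1/2}u.
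\end{equation}

We have $\Delta W=-\frac14W|\nabla\log(u/\widetilde u)|^2$. Writing $\Psi=re^{i\vartheta}$, we compute
$$
|\nabla\log(u/\widetilde u)|^2=\frac{|\Psi'|^2}{r^2}\Big\{(1-\beta)^2+\Big(\cot\vartheta+\beta\tan\big(\beta(\vartheta-\pi/2)\big)\Big)^2\Big\}\ge\frac{c|\Psi'|^2}{u^2},
$$
because the tangent is bounded. Thus $\Delta W\le-cW/d^2$. Interior estimates for positive harmonic functions give $|\nabla^4W|\le CW/d^4$. The bounds on $\Psi^{(j)}$ give $|\nabla^4u|+\rho^{-1}|\nabla^4q|\le Cu/d^4$. If $K_0$ is large, Taylor's formula and (\ref{Wsize}) show that on $\Lambda$,
$$
\Delta_\delta W\le-c(\delta/d)^2W,\qquad|\Delta_\delta u|+\rho^{-1}|\Delta_\delta q|\le C(\delta/d)^4u\le C(\delta/d)^2W.
$$
Consequently, for a large constant $A$, the functions
$$
H_\pm=\kappa u\pm\big(\epsilon q+A(\kappa+\epsilon\rho)W\big)
$$
satisfy $\pm\Delta_\delta H_\pm\le0$ on $\Lambda$. The vertices and faces of $D$ that are adjacent to $\Lambda$ but not in it lie in $\{\rho\le|\Psi|<2\rho\}$. There $q\ge\rho^2$, and so $H_-\le H\le H_+$.

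Let $v\in\Lambda$ be a vertex. For large $K_0$, Harnack's inequality for $u$, $\widetilde u$ and $q$ gives $H_+(v+\delta\tau)\ge(1-2\alpha)H_+(v)$. Therefore
$$
LH_+(v)=\Delta_\delta H_+(v)-\sum_{e:\,v_e=v}\big\{H_+(v+\delta n_e)-(1-2\alpha)H_+(v)\big\}\le0.
$$
Since $LH(v)\ge0$, the maximum principle gives $H\le H_+$ at the vertices of $\Lambda$.

At a boundary face in $\Lambda$ we have $u\le CK_1^{1/2}W$ by (\ref{Wsize}). After increasing $A$, we get $H_-\le0=H$ there. At the interior faces in $\Lambda$ we have $\Delta_\delta(H-H_-)\le0$. Hence $H\ge H_-$ at all faces of $\Lambda$. In view of (\ref{Wsize}), this proves (\ref{bar}).
\end{proof}

As a first application we prove a Liouville theorem. Let $|\xi|=1$ and $p>1/2$, and put
$$
S=\Big\{y\ne0:|\arg(y/\xi)|<\frac\pi{2p}\Big\},\qquad f_S(y)=i(p/\xi)^{1/2}(y/\xi)^{(p-1)/2},
$$
with a fixed choice of $(p/\xi)^{1/2}$. Then $-\Re(f_S^2\,dy)$ is the differential of $\Re(y/\xi)^p$. For $y_0\in\C$, the map
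\begin{equation}\label{Psi0}
\Psi_0(y)=i\big((y-y_0)/\xi\big)^p
\end{equation}
takes $y_0+S$ onto the upper half-plane. It satisfies (\ref{hyp}) for every $\rho$, with $\beta=1-1/p\in(-1,1)$ and $M$ depending only on $p$.

\begin{lemma}\label{liouville}
Let $U$ be a lattice domain of mesh $1$ that differs from $S$ only within a bounded distance of $\partial S$. There is at most one s-holomorphic function $F$ in $U$ that satisfies the boundary condition at every boundary edge, together with
\begin{equation}\label{growth}
|F(y)|\le C(1+|y|)^{(p-1)/2},\qquad\frac{F(y)}{f_S(y)}\to1\ \text{ as } y\to\infty\text{ in closed subsectors of } S.
\end{equation}
\end{lemma}

\begin{proof}
Let $F$ be the difference of two such functions. Since $\partial U$ is connected, we may normalize $H=H[F]$ to vanish at the boundary faces. Fix a small $t>0$. If $|y|$ is large and $\dist(y,\partial U)\le t|y|$, summing (\ref{dH}) along a shortest segment to $\partial U$ gives $|H(y)|\le Ct|y|^p$. Any other point is joined to such a point by an arc of the circle of radius $|y|$ lying in a fixed closed subsector, where $|F|^2=o(|y|^{p-1})$. As $t$ is arbitrary, $H(y)=o(|y|^p)$.

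Take $y_0=-K_2\xi$ with $K_2$ large. Lemma \ref{barrier} applies with $D=U$, $\Psi=\Psi_0$ and $\kappa=0$, and with $\epsilon=\epsilon(\rho)$ such that $\epsilon\rho\to0$ as $\rho\to\infty$. In the limit we get $H\le0$ at all vertices and $H\ge0$ at all faces. By (\ref{H}) every $X(v,w)$ vanishes, so $F=0$.
\end{proof}

We shall see that such a function exists when $U$ is a profile. We denote it by $F_U$ and define
\begin{equation}\label{m}
m(U)=|F_U(e)|,\qquad\text{where } e\in\partial E(U),\ v_e=0.
\end{equation}
By Lemma \ref{lemH}(iii) the choice of $e$ is immaterial. Since $U$ determines $S$, the number $m(U)$ depends only on $U$.

\section{Proof of Theorem \ref{main2}}

Let $b=b_\delta$ converge with profile $U$ to a regular point $x$ of order $p$. By Theorem \ref{factor}, it is enough to show that $F_U$ exists, that $m(U)>0$, and that
\begin{equation}\label{goal}
\delta^{-p/2}\lambda_\delta(b)\to\frac{\big(2C_\Phi(x)\big)^{1/2}}{2\pi}\,m(U).
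\end{equation}

Let $\xi$ be the unit vector along the inner bisector at $x$. By \cite[Theorem 3.9]{Pom} there is a conformal map $\Psi$ of $\Omega$ onto the upper half-plane such that, as $z\to x$,
\begin{equation}\label{Psi}
\Psi(z)\sim i\big((z-x)/\xi\big)^p,\qquad\Psi'(z)\sim(ip/\xi)\big((z-x)/\xi\big)^{p-1}.
\end{equation}
Fix boundary edges $a\to x'\ne x$, and let $h_\delta=\lambda_\delta(a)^{-2}H_a$. As a function of $\Psi$, the limit $h_{x'}$ extends harmonically across the real axis near $0$ and vanishes on it. From (\ref{cphi}), (\ref{hf}) and (\ref{Psi}) we obtain
\begin{equation}\label{kappa}
h_{x'}=\kappa\Im\Psi+O(|\Psi|^2),\qquad\kappa=\frac{2C_\Phi(x)}{|\Phi(x)-\Phi(x')|^2}.
\end{equation}

If $p\ne1$ let $x_\delta=x$, and if $p=1$ let $x_\delta$ be a point of $\partial\Omega$ nearest to $b$. By (a) and (b), $|x_\delta-b|\le K\delta$. For a large constant $K_2$ put
$$
O=\Omega-K_2\delta\xi,\qquad\Psi_\delta(z)=\Psi(z+K_2\delta\xi)-\Psi(x_\delta).
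$$
For small $\rho$ and $\delta$, the map $\Psi_\delta$ satisfies (\ref{hyp}) with $\beta=1-1/p$ and a fixed $M$. Near $x$, the domain $\Omega$ is the region above a Lipschitz graph in the direction $\xi$. So by (a), if $K_2$ is large, the points of $\overline{\Omega_\delta}$ near $x$ lie in $O$ at distance at least $K_0\delta$ from $\partial O$. The points of $\partial\Omega_\delta$ near $x$ are within $(K+K_2)\delta$ of $\partial O$.

By Lemma \ref{conv} and (\ref{kappa}) there is $C_0$, independent of $\rho$, such that $|h_\delta-\kappa\Im\Psi_\delta|\le C_0\rho^2$ on $\{|\Psi_\delta|<2\rho\}$ once $\delta<\delta(\rho)$. Hence Lemma \ref{barrier} applies to $F_a/\lambda_\delta(a)$, with $\epsilon=C_0$.

We now pass to the lattice scale. Along a subsequence, $(x_\delta-v_b)/\delta-K_2\xi$ tends to a point $y_0$. Then $\delta^{-1}(O-v_b)$ converges locally to $y_0+S$. By (\ref{Psi}), $\delta^{-p}\Psi_\delta(v_b+\delta y)$ converges to the function $\Psi_0(y)$ of (\ref{Psi0}). By (a), $U$ differs from $S$ only within a bounded distance of $\partial S$.

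The estimate (\ref{bar}) shows that $\delta^{-p}h_\delta(v_b+\delta y)$ is bounded for each vertex $y$ of $U$. By Lemma \ref{lemH}(iv), along a further subsequence,
\begin{equation}\label{blow}
\frac{F_a(v_b+\delta\,\cdot\,)}{\kappa^{1/2}\delta^{p/2}\lambda_\delta(a)}\to F\qquad\text{pointwise on } E(U).
\end{equation}
The limit $F$ is s-holomorphic and satisfies the boundary condition everywhere. The function $H=H[F]$ is nonnegative and vanishes at the boundary faces. In (\ref{bar}) let $\delta\to0$ and then $\rho\to0$. Since $H(w)\le H(v)$ whenever the face $w$ is adjacent to the vertex $v$, the two one-sided bounds combine to give
\begin{equation}\label{Hlim}
|H-\Im\Psi_0|\le Cd^{-1/2}\Im\Psi_0
\end{equation}
at all vertices and faces of $U$. Here $d(y)=\dist(y,y_0+\partial S)\ge K_0$.

Note that $\Im\Psi_0\approx d\,|y-y_0|^{p-1}$. So (\ref{Hlim}) gives the first condition in (\ref{growth}): use Theorem \ref{reg} with $r=d/4$ where $d$ is large, and Lemma \ref{lemH}(iv) elsewhere. It also shows that $t^{-p}H(ty)\to\Re(y/\xi)^p$ locally uniformly in $S$ as $t\to\infty$. By Remark \ref{compact}, with mesh $1/t$, we conclude that $F^2/f_S^2\to1$ at infinity in closed subsectors. By Theorem \ref{reg}, $F/f_S$ changes there by $o(1)$ between neighboring edges. Thus it tends either to $1$ or to $-1$.

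This proves that $F_U$ exists, and Lemma \ref{liouville} shows that every subsequential limit in (\ref{blow}) is $\pm F_U$. By (\ref{bv}), along the full sequence,
$$
\frac{\alpha\langle\sigma_a\sigma_b\rangle}{\delta^{p/2}\lambda_\delta(a)}\to\kappa^{1/2}m(U).
$$
Comparing this with (\ref{fac}) for $k=1$ and using (\ref{kappa}), we obtain (\ref{goal}).

Finally, suppose that $m(U)=0$. Then $H(0)=0$ by Lemma \ref{lemH}(iii). If $H$ vanishes at a vertex, then $F$ vanishes on the four edges at it by Lemma \ref{lemH}(iv), and $H$ vanishes at the neighboring vertices by (\ref{dH}). As $V(U)$ is connected, this gives $F=0$, contradicting (\ref{growth}). Theorem \ref{main2} is proved. \qed

\begin{remark}
If $U$ is an axis-parallel half-plane with outward normal $n$, then $F_U=\pm n^{-1/2}$ and $m(U)=1$. This recovers the half-plane constant $1/(\pi\alpha)$ of \cite{MW}. Next let $V(U)=\{y\in\Z^2:\Re y+\Im y\le0\}$. Take $F=e^{-i\pi/8}$ on the edges joining two vertices of $U$. On the boundary edges take $F(e)=m$ if $n_e=1$, and $F(e)=me^{-i\pi/4}$ if $n_e=i$. Then (\ref{shol}) reduces to $m\cos(\pi/8)=\cos(\pi/4)$, so $m(U)=2\sin(\pi/8)$. This boundary has $\sqrt2$ edges per unit length, and $\sqrt2\,m(U)=1/\cos(\pi/8)=\ell(e^{i\pi/4})$, in agreement with Theorem \ref{main1}.
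\end{remark}

\end{document}
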